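# Strata of abelian and quadratic differentials of large genus are of general type

Claude

*Autonomous unpublished manuscript*

## 1. The result

Let $k\in\{1,2\}$, and let $\mathbf m=(m_1,\dots,m_n)$ consist of nonzero integers $m_i>-k$ with sum $k(2g-2)$. The projectivized stratum $\mathcal P^k_g(\mathbf m)\subset\mathcal M_{g,n}$ parametrizes pointed curves on which $\sum m_ip_i$ is the divisor of a $k$-differential. For $k=2$ we exclude squares. This covers all holomorphic abelian differentials and all quadratic differentials with at most simple poles. The points are labelled, as in [Bu, CCM].

**Theorem.** *Suppose that $g\ge131$, or that $g$ is odd and $g\ge73$. Then every non-hyperelliptic connected component of every stratum $\mathcal P_g^k(\mathbf m)$ is of general type.*

Hyperelliptic components are unirational, so this determines the Kodaira dimension of all components in these genera. In particular, among all strata of holomorphic abelian and quadratic differentials, only finitely many non-hyperelliptic components are not of general type.

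**Previous results.** Barros and Bud proved that many strata of small genus are uniruled. Farkas and Verra showed that the odd spin moduli space, and hence the odd component of $\mathcal P^1_g(2,\dots,2)$, is of general type for $g\ge12$. For strata dominating $\mathcal M_g$, general type can be deduced from that of $\mathcal M_{g,n}$, an approach going back to Gendron.

The strongest further results known to me are those of Chen, Costantini and Möller [CCM]. They prove general type for odd minimal abelian strata with $g\ge13$, and in large genus for certain abelian strata with few zeros or equidistributed orders. Bud, Chen and Möller [BCM] added the even minimal strata in large genus.

What is new is a bound independent of the signature and the component, which also covers quadratic differentials. Bud [Bu] expects holomorphic quadratic strata to be of general type for $g\ge7$. The theorem confirms this for all but finitely many non-hyperelliptic components. It does not settle the remaining genera.

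**Method.** Computing the canonical class from periods follows Costantini–Möller–Zachhuber. From [CCM] I take the ideas of combining a Brill–Noether divisor with averaged Weierstrass-type divisors, and of extracting extra vanishing from top-level components. The main additions are a theta inequality valid for every signature (§5), and an estimate along every divisor of a resolution (§7). The latter combines monodromy eigenvalues, in the spirit of Reid–Tai, with multiplicities of the Brill–Noether divisor.

## 2. Known results and first reductions

We work over $\mathbb C$. Fix $g$ as in the theorem and a non-hyperelliptic component $Z$. Put $\varepsilon=1$ if $k=1$ and $\varepsilon=0$ if $k=2$. Then $Z$ is smooth of dimension $2g-3+n+\varepsilon$, and projectivized periods are local coordinates on it (Masur, Veech). We use the following results.

1. **Components** [KZ, La]. For $g\ge5$, a stratum has exactly one non-hyperelliptic component, unless $k=1$ and all $m_i$ are even. In that case there are two, distinguished by spin parity. Breaking up a zero [KZ, BCGGM] therefore shows that all marked points of $Z$ can collide, with limit a general point $(C,p)$ of $\mathcal P^1_g(2g-2)^{\rm odd}$, $\mathcal P^1_g(2g-2)^{\rm even}$ or $\mathcal P^2_g(4g-4)$. The even case is needed only when $Z$ has even spin.

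2. **Bullock** [Bl]. In both abelian cases $h^0((g-2)p)=1$. Moreover $h^0((g-1)p)$ is $1$ in the odd case and $2$ in the even case.

3. **Bud** [Bu, Theorems 1.1, 1.2, 2.2]. In all three cases, $C$ has no $g^1_{g+1}$ with vanishing at least $(a_0,a_1)$ at $p$ if $a_0+a_1\ge g+2$ and $a_0<a_1\le g-2$. For $k=2$ the bound $a_1\le g-2$ is unnecessary, so $h^0(gp)=1$.

4. **Harris–Mumford, Eisenbud–Harris, Logan** [HM, EH, Lo]. The space $\mathcal M_{g,n}$ is of general type for $g\ge24$. In odd genus $G$, the closure of the locus of curves with a $g^1_{(G+1)/2}$ has class a positive multiple of
$$(G+3)\lambda-\tfrac{G+1}6\delta_0-\sum_{i\ge1} i(G-i)\delta_i.$$

By semicontinuity, a general point of $Z$ satisfies
$$h^0\Big(\sum b_ip_i\Big)\le1+\varepsilon\ \text{ if }\sum b_i=g-1,\qquad h^0\Big(\sum_{i\in S}p_i\Big)=1\ \text{ if }|S|\le g-2.\tag{1}$$

Suppose $n\ge g$. Then $Z$ is not an even spin component, so $h^0(p_1+\dots+p_{g-\varepsilon})=1$. The map $(x_i)\mapsto\mathcal O(\sum_{i\le g-\varepsilon}m_ix_i)$ is therefore an immersion at $(p_i)$. Forgetting these points gives a generically finite map $Z\to\mathcal M_{g,n-g+\varepsilon}$ between spaces of equal dimension, so $Z$ is of general type. **From now on, $n\le g-1$.**

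We write $\lambda$, $\delta=\sum\delta_i$ and $\kappa=12\lambda-\delta$ for classes pulled back from $\overline{\mathcal M}_g$. On $\overline{\mathcal M}_{g,n}$, let $\delta_{0,I}$ be the rational tail divisors, and put
$$\delta_{\rm rt}=\sum_I\delta_{0,I},\qquad \omega_i=\psi_i-\sum_{I\ni i}\delta_{0,I},\qquad \psi=\sum\psi_i,\qquad \varpi=\sum\omega_i.$$
The Hodge bundle and the dualizing sheaf of the universal unpointed stable curve are nef, as are $\kappa$, $\psi_i$ and $\omega_i$. The class $\lambda$ is semiample, and $\kappa_1=\kappa-\delta_{\rm rt}+\psi$ is ample.

Finally, set
$$\theta=\frac5{2g-2},\qquad c=\frac74-\theta,\qquad s=\begin{cases}37/6&g\text{ odd},\\311/50&g\text{ even}.\end{cases}$$
Then
$$\eta:=11-12\theta-cs>0,\qquad c(10-s)\ge\tfrac{13}2,\qquad c>\tfrac{12}7.\tag{2}$$
By monotonicity, it suffices to check these at $g=73$ and $g=132$.

## 3. A divisor and its multiplicities

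**Lemma 1.** *There is an effective $\mathbb Q$-divisor $D$ on $\overline{\mathcal M}_g$, not containing the image of $Z$, with*
$$D\equiv s\lambda-\delta_0-\sum_{i\ge1}d_i\delta_i,\qquad d_i\ge\frac{6i(g-i)}{g+3}.$$

*Proof.* It suffices to avoid the curve $C$ of §2. Since $\lambda$ is semiample, a smaller $\lambda$-coefficient is also enough. For odd $g$, take the gonality divisor and apply Bud's theorem with $(a_0,a_1)=(\frac{g+1}2,\frac{g+3}2)$.

For even $g$, pull back the gonality divisor of genus $g+1$ to $\overline{\mathcal M}_{g,1}$ by attaching an elliptic tail. We obtain
$$D'\equiv(g+4)\lambda+g\psi-\tfrac{g+2}6\delta_0-\sum_{i=1}^{g-1}i(g+1-i)\delta_i',$$
where $i$ is the genus of the unmarked side. If $(C,p)\in D'$, limit linear series give a $g^1_{g/2+1}$ on $C$ with vanishing at least $(0,2)$ at $p$. Bud's theorem with $(a_0,a_1)=(g/2,g/2+2)$ excludes this.

Thus $D'$ meets the fibre of $\pi:\overline{\mathcal M}_{g,1}\to\overline{\mathcal M}_g$ over $[C]$ in a finite set. For a general ample $\mathbb Q$-divisor $H$ with class close to $\psi$, the effective divisor $\pi_*(D'\cdot H)$ avoids $[C]$. Using $\pi_*\psi^2=\kappa$, we compute
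$$\pi_*(D'\cdot\psi)=(2g^2+18g-8)\lambda-\frac{g^2+4g-2}{3}\delta_0-\sum_{i\ge1}2(g+1)i(g-i)\delta_i.$$
After normalizing the $\delta_0$-coefficient, the $\lambda$-coefficient is $6+\frac{30g-12}{g^2+4g-2}<s$, and the bounds on $d_i$ hold strictly. ∎

**Lemma 2.** *Let $\mu(C)$ be the multiplicity of $D$ at the origin of the deformation space of a stable curve $C$.*

* *(a) If an irreducible component of arithmetic genus $1\le i\le6$ meets the rest of $C$ in $m\le5$ nodes, all nonseparating, then $\mu(C)\ge12-s-m$.*
* *(b) If $C$ consists of two smooth curves of positive genus meeting in two points, then $\mu(C)\ge\frac12$.*
* *(c) If $C$ is an irreducible double cover of a smooth curve of genus $\gamma\le1$, then $\mu(C)\ge2$.*

*Proof.* In each case $C$ lies in the image of a smooth stack $\mathcal S$, unramified over $\overline{\mathcal M}_g$: a product of moduli spaces of pointed curves, or a stack of double covers. By semicontinuity it suffices to bound the generic multiplicity $\mu$ along $\mathcal S$.

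After clearing denominators, the leading term of the equation of $D$ is a nonzero section of $\mathcal O(D)\otimes\operatorname{Sym}^\mu N^\vee$, where $N^\vee$ is the conormal bundle. Suppose a complete curve $\Sigma$ passes through a general point of $\mathcal S$, and $N^\vee|_\Sigma$ is a sum of line bundles of degree one. Then $\mu\ge-D\cdot\Sigma$.

(a) A general curve of genus $i=1,\dots,6$ is, respectively, a plane cubic, a $(2,3)$-curve on a quadric, a plane quartic, a $(3,3)$-curve, or a member of $|-2K|$ on a del Pezzo surface of degree $4$ or $5$. Take a Lefschetz pencil with $m$ general points of the curve among its base points. It has $\lambda$-degree $i$ and, respectively,
$$n_i=12,\ 20,\ 27,\ 34,\ 40,\ 47$$
singular fibres, all irreducible. Glue fixed curves along the $m$ exceptional sections. Then $N^\vee|_\Sigma=\mathcal O(1)^m$. Since $n_i\ge5+7i$, we get
$$-D\cdot\Sigma=n_i-m-si\ge12-s-m.$$

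(b) Let $i\le(g-1)/2$ be the smaller genus. The two nodes give $N^\vee=L_1\oplus L_2$. Choose a nonzero component of the leading term, say in $\mathcal O(D)\otimes L_1^{\mu_1}\otimes L_2^{\mu_2}$. Move the first attaching point along the curve of genus $i$. On this family, $L_1,L_2,\lambda,\delta_0,\delta_i$ have degrees $2i-1,1,0,-2i,1$. Therefore
$$2i-d_i+(2i-1)\mu_1+\mu_2\ge0.$$
Adding the symmetric inequality gives $\mu\ge d_i/i-2\ge\frac12$.

(c) Let $\bar C$ be general of genus $\gamma$, and let $M$ have degree $g+1-2\gamma$. Take the double cover of $\bar C\times\mathbb P^1$ branched along a general member of $|M^2\boxtimes\mathcal O(2)|$. This family has irreducible nodal fibres, with $\lambda=g-\gamma$ and $\kappa=4(g-1)$.

The involution fixes the smoothing parameters of the nodes. Hence $N^\vee|_\Sigma$ is the anti-invariant part of $\pi_*\omega_\pi^2$, namely $H^0(K_{\bar C}^2\otimes M)\otimes\mathcal O(1)$. Thus
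$$\mu\ge(12-s)(g-\gamma)-4(g-1)\ge2.\qquad∎$$

A general point of $Z$ has no automorphisms. Indeed, by Riemann–Hurwitz, a family of dimension at least $2g-2$ of pointed curves with an automorphism of prime order consists of hyperelliptic or bielliptic curves. These lie in $D$ by (c).

## 4. The canonical class

Let $Y$ be a smooth projective resolution of the closure of $Z$ in the coarse moduli space $\overline M_{g,n}$. We must show that $K_Y$ is big. Write $A\succeq B$ if $A-B$ is pseudoeffective. For numbers $x_E$ indexed by the prime divisors of $Y$, write $[x]=\sum x_EE$. Put $\mathbf e(x)=e^{2\pi ix}$.

Over a dense open subset of $Y$ there is a family of pointed curves. After shrinking this subset, fix a relative $k$-differential $q$ with divisor $\sum m_ip_i$.

### Data along a divisor

Let $y,y_2,y_3,\dots$ be coordinates at a general point of a prime divisor $E=\{y=0\}$. After a minimal base change $y=t^d$, the family extends to stable pointed curves. The deck transformation induces an automorphism $\sigma$ of order $d$ of the central fibre $C_0$, fixing the marked points. Call $E$ *special* if $C_0$ is singular or $d>1$.

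For a vertex $v$ of the dual graph, let $C_v$ be the normalized component. Its *special points* are its marked points and the preimages of nodes. Put
$$\chi_v=2g(C_v)-2+\#\{\text{special points}\}>0.$$
Define $h_v\in\mathbb Q$ by requiring that $y^{-kh_v}q$ have a nonzero limit $q_v$ on $C_v$.

A node $e$ joining $v$ to $w$ has equation $uu'=y^{\ell_e}$, with *length* $\ell_e\in\frac1d\mathbb Z_{>0}$. If $u$ is the coordinate on $C_v$, then locally
$$q=\text{unit}\cdot\big(y^{h_v}u^a\,du/u\big)^k,\qquad a=(h_w-h_v)/\ell_e.\tag{3}$$
We call $a$ the *slope* at this special point, and call $e$ *horizontal* if $a=0$. The slope at $p_i$ is $1+m_i/k>0$.

The slopes at $v$ sum to $\chi_v>0$. Hence from any vertex one reaches a marked point by following positive slopes. Intersecting the divisor of $q$ with the log dualizing sheaf gives
$$\kappa_1\equiv\Big[\sum_v\chi_vh_v\Big].$$
Define $\xi=[\min_v h_v]$.

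Let $X$ be a nearby fibre with small open discs around the marked points removed. It is a union of pieces $X_v$ and annuli $X_e$. Let $\mathbb L$ be the constant sheaf $\mathbb Q$ if $k=1$, and the rational sign local system of $\sqrt q$ if $k=2$. Homology and cohomology of subsurfaces of $X$ always have coefficients in $\mathbb L$.

Let $X_{\le\tau}$ consist of the $X_v$ with $h_v\le\tau$ and the annuli between them. Define $X_{<\tau}$ similarly, and let $R_\tau$ be the union of the horizontal annuli at height $\tau$.

Restriction from $H^1(X)$ to $H^1(X_{\le\tau})$, or to $H^1(X_{<\tau}\sqcup R_\tau)$, is surjective. Indeed, every component of the complement meets $\partial X$, so the relative $H^2$ vanishes. Thus $H^1(X)$ has a filtration with graded pieces
$$G_\tau=\ker\big(H^1(X_{\le\tau})\to H^1(X_{<\tau})\big),$$
and $G_\tau$ surjects onto $H^1(R_\tau)$.

The monodromy $T$ around $E$ is quasi-unipotent, is defined over $\mathbb Q$, and preserves this filtration. Write its eigenvalues on $G_\tau$ as $\mathbf e(\tau+w)$ with $0\le w<1$. Let $\operatorname{age}_E$ be the sum of all these $w$, over all $\tau$. Finally put
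$$\beta_E=\int_{\min h_v}^\infty\big(\dim H^0(X_{\le\tau})-\varepsilon\big)\,d\tau.$$

**Proposition 3.**
$$K_Y\succeq\kappa_1+\varepsilon\xi-[\beta]+\sum_{E\ \mathrm{special}}(\operatorname{age}_E-1)E.$$

*Proof.* Let $z_j$ be the periods of $q^{1/k}$ on a basis of $H_1(X,\partial X)\cong H^1(X)$, with relative cycles extended to the marked points. Consider the top form
$$\Omega=\sum_j(-1)^jz_j\bigwedge_{l\ne j}dz_l.$$
Monodromy preserves a lattice, so $\Omega^{\otimes2}$ is single-valued. It is nonzero because projectivized periods are coordinates. The following estimates show that it is meromorphic on $Y$ and bound its divisor.

By duality, a class in $\ker(H^1(X)\to H^1(X_{<\tau}))$ is represented by a cycle in the pieces of height at least $\tau$ and the annuli between them. By (3), its period is $O(|y|^\tau|\log y|)$ on sectors.

Choose a complex basis of generalized eigenvectors adapted to the filtration. A basis vector belonging to $G_\tau$, with eigenvalue $\mathbf e(\tau+w)$, has period
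$$y^{\tau+w}\sum_l f_l\,(\log y)^l$$
with single-valued $f_l$. The growth bound holds for all its monodromy translates. Since $w<1$, each $f_l$ is holomorphic along $E$.

Up to a constant, $\Omega=\det(z_j,y\partial_yz_j,\partial_{y_2}z_j,\dots)\,\frac{dy}y\wedge dy_2\wedge\cdots$. Therefore
$$\operatorname{ord}_E\Omega+1\ge\sum_\tau\tau\dim G_\tau+\operatorname{age}_E.$$
Since $\dim H^1(X_{\le\tau})=\sum_{h_v\le\tau}\chi_v+\dim H^0(X_{\le\tau})$, summation by parts gives
$$\sum_\tau\tau\dim G_\tau=\sum_v\chi_vh_v+\varepsilon\min h_v-\beta_E.$$

If $E$ is not special, there is a single vertex $v$, and every period is $y^{h_v}$ times a holomorphic function. Then $\operatorname{ord}_E\Omega\ge(\chi_v+\varepsilon)h_v$, without the loss of $1$. ∎

## 5. Two positivity statements

Let $\ell_E^{\rm ev}$ be the total length of the edges whose slope is an even integer.

**Proposition 4 (theta inequality).**
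$$\lambda+\varepsilon\xi+\frac\psi4+\theta\kappa+\frac{\varpi}{g-1}\ \succeq\ [\beta]+\frac14[\ell^{\rm ev}].$$

*Proof.* Pass to a finite normal cover $B\to Y$ carrying a stable family, ramified enough that all heights $h_v$ are even integers. Heights, lengths and $\beta$ scale by the ramification index. It therefore suffices to prove the inequality for Weil divisor classes on $B$ and push forward.

Outside codimension two, $B$ is smooth, and resolving the nodes gives a regular semistable family $\pi:\mathcal X\to B$. Define $h_w$ on the new components as before. It interpolates linearly along each chain. Put $P=\sum p_i$.

*Step 1: a slope bound.* Let $\omega_{\rm st}$ be the pullback of the dualizing sheaf of the unpointed stable model, and set
$$\Phi(\mathcal N)=\frac{\pi_*(\mathcal N\cdot\omega_{\rm st})}{2g-2}.$$
Then $\Phi(\omega_\pi)=\kappa/(2g-2)$ and $\Phi(p_i)=\omega_i/(2g-2)$. For a line bundle $\mathcal N$ and a subsheaf $W\subset\pi_*\mathcal N$ of rank $r$,
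$$r\Phi(\mathcal N)\succeq c_1(W).\tag{4}$$
Indeed, on the $r$-fold fibre product, the evaluation determinant defines an effective divisor of class $\sum\mathrm{pr}_j^*\mathcal N-c_1(W)$. Intersect its closure with the nef classes $\mathrm{pr}_j^*\omega_{\rm st}$ and push forward.

*Step 2: Riemann–Roch.* Round each $m_i/2k$ up or down to an integer $b_i$, with $\sum b_i=g-1$. Put $x_i=b_i-m_i/2k$ and
$$\mathcal L=\mathcal O\Big(\sum b_ip_i+\sum_w\lfloor h_w/2\rfloor C_w\Big),\qquad \mathcal L'=\omega_\pi\otimes\mathcal L^{-1},$$
where the $C_w$ are the vertical prime divisors. Then
$$\mathcal L-\tfrac12\omega_\pi\sim_{\mathbb Q}\sum x_ip_i+F,\qquad F=\sum_w(\lfloor h_w/2\rfloor-h_w/2)C_w.$$
The divisor $F$ is supported on the chains, so it misses the sections.

Let $u_e$ be the fractional part of half the slope of $e$. Along that chain, the coefficients of $F$ have increments $-u_e$ or $1-u_e$, with total zero. The chain therefore contributes $-u_e(1-u_e)\ell_e$ to $F^2$. Grothendieck–Riemann–Roch and $\pi_*(c_1(\omega_\pi)^2)=12\lambda-[\sum\ell_e]$ give
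$$-2c_1(R\pi_*\mathcal L')=\lambda+\sum x_i^2\psi_i-\Big[\sum_e(u_e-\tfrac12)^2\ell_e\Big].\tag{5}$$
The last bracket is at least $\frac14[\ell^{\rm ev}]$.

*Step 3: a connection.* Put $V=\pi_*\mathcal L$ and $V'=\pi_*\mathcal L'$. They have a common rank $r\le1+\varepsilon$, by (1). Let $J_1$ be the divisor measuring the torsion of $R^1\pi_*\mathcal L'$.

Regard $q$ as a rational section of $(\mathcal L')^k$. Declaring it flat defines an $\mathcal O_B$-linear connection
$$\nabla:\mathcal L'\to\mathcal L'\otimes\omega_\pi(P).$$
This map is regular, because locally $q$ is a unit times a monomial in equations of sections and fibre components.

Let $\Lambda$ be the kernel of $\nabla$ on $V'$. For $k=2$ it is zero. For $k=1$ it is the saturated line bundle generically spanned by $q$. The order of $q$ in $\mathcal L'$ along $C_w$ is then $h_w-\lfloor h_w/2\rfloor$, whose minimum is $\frac12\min h_v$. So in both cases $c_1(\Lambda)=\varepsilon\xi/2$.

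Let $V''\subset\pi_*(\mathcal L'\otimes\omega_\pi(P))$ be the saturation of $\nabla V'$, and let $J_2$ be the divisor measuring $V''/\nabla V'$. Relative duality gives
$$-c_1(R\pi_*\mathcal L')=J_1+J_2-c_1(V)-c_1(V'')-\varepsilon\xi/2.\tag{6}$$

*Step 4: we claim that $J_1+J_2\ge\frac12[\beta]$.* Restrict to a general disc transverse to a prime divisor, with parameter $t$. Put $Q=\mathbb C\{t\}[1/t]/\mathbb C\{t\}$. There is an exact sequence
$$0\to V'\otimes Q\to H^0(\mathcal L'\otimes Q)\to\operatorname{Tors}H^1(\mathcal L')\to0.$$
Let $\mathcal K$ be the kernel of $\nabla$ on the middle term. Its intersection with $V'\otimes Q$, taken modulo $\Lambda\otimes Q$, has dimension $\operatorname{ord}J_2$. Hence
$$\dim\mathcal K/(\Lambda\otimes Q)\le\operatorname{ord}(J_1+J_2).$$

For an integer $j$, let $U$ be a connected component of $\bigcup_{h_w<2j}C_w$. It corresponds to a component of $X_{<2j}$. Suppose $\mathbb L$ is trivial on that component. Since the original heights are integers, $q$ has a single-valued $k$-th root $\omega_U$ near $U$.

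As a section of $\mathcal L'$, the form $t^{-j}\omega_U$ has poles only along $U$. Indeed, on adjacent components $h_w-\lfloor h_w/2\rfloor\ge j$, and at marked points of $U$ the positive integer $m_i/k$ is at least $b_i$. Its polar part is therefore an element of $\mathcal K$.

These elements are linearly independent. For fixed $j$ their supports are disjoint. For different $j$, compare pole orders on an original component $C_v\subset U$, where the pole order is $j-h_v/2>0$. If $k=1$, dividing by $\Lambda\otimes Q$ removes one dimension for each $j$. We obtain
$$\dim\mathcal K/(\Lambda\otimes Q)\ge\sum_{2j>\min h_v}\big(\dim H^0(X_{<2j})-\varepsilon\big)=\beta/2,$$
which proves the claim.

*Step 5: averaging.* By (4), the class $2c_1(V)+2c_1(V'')$ is bounded above by
$$2(r-\varepsilon)\Phi(\omega_\pi^2(P))+2\varepsilon\Phi(\mathcal L)\ \preceq\ \frac{5\kappa+2\varpi+2\varepsilon\sum x_i\omega_i}{2g-2}.$$
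The vector $(m_i/2k)$ is a convex combination of the permitted roundings $(b_i)$. Under this averaging, $x_i$ has mean zero and $x_i^2$ has mean at most $\frac14$. Combining (5), (6) and Step 4, and then averaging, proves the proposition. ∎

**Lemma 5.** *On $Y$ we have $\varpi\succeq\frac{g-3}{g-2}\delta_{\rm rt}$.*

*Proof.* We may assume $n\ge2$. Contract the rational tails, allowing sections to meet. For $|S|=\min(n,g-2)$, evaluation of the Hodge bundle on $\sum_{i\in S}p_i$ is generically surjective by (1). Since the Hodge bundle is nef, the determinant of the target is pseudoeffective:
$$\sum_{i\in S}\omega_i-\sum_I\binom{|I\cap S|}2\delta_{0,I}\succeq0.$$
Averaging over $S$ gives $\varpi\succeq\frac{|S|-1}{n-1}\delta_{\rm rt}$. Now use $n\le g-1$. ∎

## 6. Proof of the theorem

Propositions 3 and 4 give
$$K_Y\succeq(11-12\theta)\lambda-(1-\theta)\delta+\Big(\tfrac34\psi-\tfrac{\varpi}{g-1}-\delta_{\rm rt}\Big)+\tfrac14[\ell^{\rm ev}]+\sum_{E\ \rm special}(\operatorname{age}_E-1)E.$$
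By Lemma 5 and $\psi\succeq\varpi+2\delta_{\rm rt}$, the large parenthesis is $\succeq\psi/20+\delta_{\rm rt}$. By Lemma 1 and (2),
$$(11-12\theta)\lambda-(1-\theta)\delta\succeq\eta\lambda+cD+\tfrac34\delta_0+8\sum_{i\ge1}\delta_i.$$

Let $\nu_E\ge0$ be the coefficient of $E$ in the pullback of $D$. Define
$$A_E=\operatorname{age}_E+c\nu_E+\sum_ew_e\ell_e,$$
with the following weights.

| Edge | $w_e$ |
|---|---|
| nonseparating, with even integer slope | $1$ |
| other nonseparating | $3/4$ |
| cutting off a rational tail | $1$ |
| other separating | $8$ |

We have shown
$$K_Y\succeq\eta\lambda+\frac\psi{20}+\sum_{E\ \rm special}(A_E-1)E.$$
The class $\eta\lambda+\psi/20$ is big, since $\lambda$ and $\psi$ are nef and $12\lambda+\psi\succeq\kappa_1$. The theorem therefore follows from the next proposition.

## 7. The local inequality

**Proposition 6.** *Every special divisor satisfies $A_E\ge1$.*

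Suppose that $A=A_E<1$, so that also $\operatorname{age}<1$. We use three elementary facts.

* If $C^{\rm st}$ is the unpointed stable model of $C_0$, then $\nu_E\ge\mu(C^{\rm st})/d$.
* If $\sigma^j$ fixes a node $e$, it acts on the tensor product of the two tangent lines by $\mathbf e(\pm j\ell_e)$.
* If $T$ cyclically permutes $o$ summands, each of dimension $r$, of a subquotient of $G_\tau$, they contribute at least $r(o-1)/2$ to the age.

The monodromy representations below are rational, so inverting or dualizing them does not change their eigenvalues.

### Step 1: eigenvalues at one height

Put $\zeta=\mathbf e(\tau)$. After multiplying $T$ and $\zeta$ by a common sign, write $\zeta=\mathbf e(-a)$ with $0\le a<\frac12$. A conjugate pair $\mathbf e(\pm\alpha)$, with $0<\alpha<\frac12$, contributes $2a$ to the age if $\alpha\le a$, and $1+2a$ otherwise. So $\alpha\le a$ for every pair.

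If there is exactly one nonreal pair, its order is $3$, $4$ or $6$. If there are at least two, then $a<\frac14$, and all Galois conjugates of these eigenvalues have positive real part. The only such nonreal roots of unity have order $6$. To see this, apply the arithmetic–geometric mean inequality to the conjugates of $2\cos2\pi\alpha$, whose sum is at most $1$. In this case there are exactly two pairs.

We conclude that if $\zeta$ is real, all eigenvalues of $G_\tau$ are real. If $\zeta$ is a nonreal eigenvalue of $G_\tau$, then $\zeta^{\pm1}$ are the only nonreal ones, and one of the following holds:

* $\zeta$ has order $4$ and multiplicity one, and $G_\tau$ contributes at least $\frac12$ to the age;
* $\zeta$ has order $3$ or $6$ and multiplicity at most two, and $G_\tau$ contributes at least $\frac13$.

### Step 2: the contribution of a vertex

Let $W_v$ be the union of the pieces in the $\sigma$-orbit of $v$, and let $N=N_v$ be the order of $\sigma$ on the corresponding components. Let $\bar C_v$ be their quotient, of genus $\bar g$ with $\bar n$ special points. Put $\bar\chi=2\bar g-2+\bar n\ge-1$. Let $e_1,\dots,e_u\ge2$ be the orders of the branch points that are not special.

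The monodromy lifts $\sigma$ to $\mathbb L$, and $q_v^{1/k}$ is an eigenform with eigenvalue $\zeta=\mathbf e(h_v)$. Twisting by $\zeta^{-1}$ gives an action of $\mathbb Z/N$ fixing this form. At a nonspecial ramification point the form is nonzero. The stabilizer therefore acts on the twisted fibre of $\mathbb L$ by a faithful character $j_l\in(\mathbb Z/e_l)^\times$.

Taking Euler characteristics on the quotient, the multiplicity of $\zeta\mathbf e(j/N)$ in $V_v:=[H^1(W_v)]-[H^0(W_v)]$ is
$$M_j=\bar\chi+\#\{l:j\not\equiv j_l\bmod e_l\}.\tag{7}$$
Riemann–Hurwitz gives $0<\chi_v\le NM_0$, so $M_0\ge1$.

Additivity of Euler characteristics gives, as virtual representations,
$$[G_\tau]=\sum_{\text{orbits at height }\tau}V_v+[H^1(R_\tau)]-[H^0(R_\tau)]+[H^0(X_{\le\tau})]-[H^0(X_{<\tau})].\tag{8}$$
The other annuli and the gluing circles contribute zero, because they carry invariant orientations.

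We now examine the possible negative terms.

**The terms $H^0(X_{\le\tau})$ and $H^0(X_{<\tau})$.** Every component of $X_{\le\tau}$ on which $\mathbb L$ is trivial is invariant. Otherwise, let $\tau_0$ be its minimal height, and choose a component $U$ of $X_{\le\tau_0}$ inside it. Then $U$ is not invariant and $\dim H^1(U)\ge2$, so its orbit contributes at least $1$ to the age. Hence these terms have only eigenvalues $\pm1$.

**Negative $M_j$.** This requires $\bar\chi=-1$. The special points then form one orbit, so all their slopes are positive. Thus $W_v$ is a union of components of $X_{\le h_v}$, and $H^0(W_v)$ has only real eigenvalues.

**Horizontal annuli.** Since $G_\tau$ surjects onto $H^1(R_\tau)$, their orbits have size at most two. An orbit of size one contributes real eigenvalues. An orbit of size two contributes zero unless $\sigma^2$ reverses its edges. In that case $H^1$ has eigenvalues $\pm\zeta$, because the residues are nonzero. Then $H^0$ has eigenvalues $\pm i\zeta$, and $\zeta^2=\pm1$.

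We obtain the following statement.

> $(*)$ If $\zeta\mathbf e(j/N)$ is nonreal, then $M_j\ge0$, and this eigenvalue has multiplicity at least $M_j$ in $G_{h_v}$.

There is one possible exception: $\zeta$ is real, the eigenvalue is $\pm i$, and a reversed pair of horizontal edges lies at that height. We exclude it next.

### Step 3: the possible vertices

Let $L=\operatorname{lcm}(e_l)$, with $L=1$ if $u=0$. Two observations restrict $N$:

* The element $\sigma^{N/e_l}$ acts on the cotangent line of the corresponding fixed point by $\pm\zeta^{N/e_l}$. This number therefore has order $e_l$.
* By (7), $M_j=M_0\ge1$ whenever $L\mid j$. So $V_v$ contains $\zeta$ times every $(N/L)$-th root of unity.

Suppose the exception occurs, and let $v$ be an endpoint of a reversed edge $e$. Then $L\le2$. By Step 1 and the remaining cases of $(*)$, we have $N/L\mid4$. Thus $\sigma^8$ is trivial on both branches. Since $\sigma^2$ interchanges them, it acts on the tensor product of their tangent lines by $\pm1$. Hence $\ell_e\ge\frac14$. The two edges contribute at least $\frac12$ to $A$ through their lengths, and $\frac12$ through the age. This is a contradiction, so $(*)$ always holds.

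Step 1 now leaves three types of vertex with $N_v\ge3$.

**(a) $\zeta$ is real.** Then $L\le2$ and $N/L\le2$, so $N=4$ and all $e_l=2$. Also $0=M_1=\bar\chi$, so $\bar g=0$ and $\bar n=2$. The kernel of $H^1(W_v)\to H^1(\partial W_v)$ is a subquotient of $G_{h_v}$, and contains $-\zeta$ at least $u-2$ times. Thus $M_0=u\le3$.

**(b) $\zeta$ has order $4$.** Then $M_0=1$, $L\mid4$ and $N/L\mid4$. If $L=4$, then $N/4$ is odd. Hence $N\in\{4,8\}$. This height contributes at least $\frac12$ to the age.

**(c) $\zeta$ has order $3$ or $6$.** Then $M_0\le2$, $L\mid6$ and $N/L\in\{1,3\}$. If $3\mid L$, then $9\nmid N$. Hence $N\in\{3,6\}$. This height contributes at least $\frac13$.

In all three types $\chi_v\le12$. Moreover, $d=\operatorname{lcm}_vN_v$ divides $24$.

Call a special point of $C_v$ *free* if its orbit has $N_v$ elements. An invariant vertex of type (a) has no free special point. Indeed, a cyclic quartic cover of $\mathbb P^1$ has at least two totally ramified points, and these must be special. It follows that a vertex of type (a) with a free special point has orbit size two, while one without a free special point has exactly two special points.

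### Step 4: the case $d\ge3$

Let $v$ have $N_v\ge3$ and no free special point. Then $C_v$ has positive genus, because a finite cyclic group acting on $\mathbb P^1$ has at most two nonfree points. Since $\chi_v\le12$, its image in $C^{\rm st}$ has arithmetic genus between $1$ and $6$, and meets the rest in $m\ge1$ nodes.

If one of these nodes is separating, then $A\ge\operatorname{age}+8/d$. Otherwise $m\ge2$. For $m\le5$, Lemma 2(a) and (2) give
$$d(A-\operatorname{age})\ge\tfrac34m+c(12-s-m)\ge10-m.$$
For $m\ge6$, the lengths alone give $d(A-\operatorname{age})\ge\frac92$. Therefore
$$A\ge\operatorname{age}+\frac9{2d},\qquad\text{and}\qquad A\ge\operatorname{age}+\frac8d\ \text{ if $v$ has type (a)}.\tag{9}$$

Now choose $v$ with $N_v\ge3$ maximal under divisibility, and with $4\mid N_v$ if $4\mid d$. If $v$ has no free special point, (9) gives the following lower bounds for $A$.

| $d$ | $3,4$ | $6$ | $8$ | $12$, type (a) | $12$, type (b) | $24$ |
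|---|---|---|---|---|---|---|
| bound | $\frac98$ | $\frac13+\frac34$ | $\frac12+\frac9{16}$ | $\frac13+\frac23$ | $\frac56+\frac38$ | $\frac56+\frac3{16}$ |

All are at least $1$. So $v$ has a free special point, necessarily over a node.

The vertex $w$ across this node satisfies $N_v\mid N_w$, hence $N_w=N_v$. The orbit of the node consists either of $N_v$ edges of length at least $1/N_v$, or of $N_v/2$ reversed edges of length at least $2/N_v$. Its total length is at least $1$, so $\operatorname{age}<\frac14$.

Thus $d=4$, and only type (a) occurs. By (9), every vertex with $N=4$ has a free special point, and hence orbit size two. A vertex carrying a marked point is invariant, so it has $N\le2$. By connectedness, some edge joins a vertex with $N=4$ to one with $N\le2$. Its orbit supplies at least two further edges, each of length at least $\frac14$. Hence $A\ge\frac34\cdot\frac32>1$, a contradiction.

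### Step 5: the case $d\le2$

All lengths lie in $\frac12\mathbb Z$, so $A<1$ forces $\sum\ell_e\le1$.

A loop is horizontal and has weight $1$. If it is the only edge, its length is an integer. Indeed, an involution of an irreducible curve either exchanges the two branches or acts on them by the same sign. Also, two components of positive genus joined by two edges give $A\ge\frac34+\frac c4>1$, by Lemma 2(b).

In view of the weights, only the following possibilities remain, all with $d=2$:

1. $C_0$ is smooth.
2. A smooth curve carries one rational tail, attached by an edge of length $\frac12$.
3. A smooth curve of genus $g-1$ is joined to a rational component by two nonhorizontal edges of length $\frac12$.

Let $C_v$ be the component of positive genus. The involution is nontrivial on it. Otherwise it would also fix all special points of the rational component, and would be trivial.

We have $H^0(X_{<h_v})=0$, because $\mathbb P^1$ has no nonzero holomorphic one-form. By (7) and (8), $-\zeta$ occurs in $G_{h_v}$ at least $M_1=\bar\chi$ times. Thus $\operatorname{age}\ge\bar\chi/2$, which forces $\bar g\le1$.

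In cases 1 and 2, and in case 3 when the nodes are exchanged, $C^{\rm st}$ is an irreducible double cover of $\bar C_v$. Lemma 2(c) gives $A\ge c>1$.

Finally, suppose both nodes are fixed in case 3. Since $A\ge\frac34+\operatorname{age}$, we have $\bar g=0$ and $\bar n=2$. So $C_v$ is hyperelliptic, and its only special points are two Weierstrass points $z_1,z_2$. Their slopes are equal and sum to $\chi_v=2g-2$, so both are $g-1$.

If $g-1$ is even, both edges have weight $1$, and $A\ge1$. If $g-1$ is odd, then $(g-2)(z_1+z_2)$ is a canonical divisor on $C_v$. Thus $q_v$ is the $k$-th power of a holomorphic one-form, which is anti-invariant under the hyperelliptic involution. Consequently $H^0(X_{\le h_v})$ contributes the eigenvalue $-\zeta$ to (8), and $A\ge\frac34+\frac12$.

Every case contradicts $A<1$. This proves Proposition 6 and the theorem. ∎

## References

* [BCGGM] M. Bainbridge, D. Chen, Q. Gendron, S. Grushevsky, M. Möller, *Strata of k-differentials*.
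* [BCM] A. Bud, D. Chen, M. Möller, *The Kodaira dimension of even-spin strata of Abelian differentials*.
* [Bl] E. Bullock, *Subcanonical points on algebraic curves*.
* [Bu] A. Bud, *Brill–Noether loci and strata of differentials* (the source paper).
* [CCM] D. Chen, M. Costantini, M. Möller, *On the Kodaira dimension of moduli spaces of Abelian differentials*.
* [EH] D. Eisenbud, J. Harris, *The Kodaira dimension of the moduli space of curves of genus ≥ 23*.
* [HM] J. Harris, D. Mumford, *On the Kodaira dimension of the moduli space of curves*.
* [KZ] M. Kontsevich, A. Zorich, *Connected components of the moduli spaces of Abelian differentials with prescribed singularities*.
* [La] E. Lanneau, *Connected components of the strata of the moduli spaces of quadratic differentials*.
* [Lo] A. Logan, *The Kodaira dimension of moduli spaces of curves with marked points*.
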